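\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Non-commutative semigroup transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
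We show that the weak type $(1,1)$ inequality for non-commutative martingale
transforms is a special case of an inequality for arbitrary contraction
semigroups. Let $\M$ be a semi-finite von Neumann algebra, and call $A$ a
generator if $(e^{-tA})_{t\ge0}$ is contractive on $L^1(\M)$ and on $L^2(\M)$.
If $T$ is bounded on $L^2(\M)$ and vanishes on $\ker A$, and if $A$, $(1+T)A$
and $(1-T)A$ are generators, then
$$\|Tx\|_{1,\infty}\le (6\|T\|+2)\|x\|_1 .$$
No positivity, self-adjointness, dilation or kernel estimate is assumed. As a
first application, $m(A)$ is of weak type $(1,1)$ for every generator $A$ and
every bounded holomorphic function $m$ on a sector of half-angle larger than
$\pi/2$. Hence every non-commutative diffusion semigroup has a bounded
$H^\infty$-calculus on $L^p$ for $1<p<\infty$, which answers a question of
Junge, Le~Merdy and Xu. As a second application, H\"ormander--Mikhlin Schur
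multipliers on $\R^n$ with more than $n/2$ derivatives are of weak type
$(1,1)$. We also obtain an endpoint form of Lamberton's maximal regularity
theorem.
\end{abstract}

\maketitle

\section{Introduction}

Much of the $L^p$-theory of martingales and singular integrals flows from
estimates at $p=1$. For non-commutative martingales, whose $L^p$-theory starts
with Pisier and Xu \cite{PX}, the basic estimate of this kind is due to
Randrianantoanina \cite{Ra}: martingale transforms map $L^1$ into weak $L^1$, as
they do in Burkholder's classical theorem \cite{Bu}. The proof rests on the
projections of Cuculescu \cite{Cu}. The same projections later gave weak type
inequalities for singular integrals of operator-valued functions
\cite{Pa,CCP,HWWX} and, through transference, the solution of the
Nazarov--Peller conjecture \cite{CPSZ}. In each of these results there is a
filtration behind the operator.

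Here we are concerned with operators that come with no filtration, and we have
two families in mind. The first consists of the functions $m(A)$ of the
generator of a contraction semigroup. On commutative spaces, their
$L^p$-boundedness is known in great generality from the work of Stein \cite{St},
Cowling \cite{Co}, and Carbonaro and Dragi\v cevi\'c \cite{CD}. Weak type
estimates, in contrast, have traditionally required kernel bounds on a metric
measure space, as in \cite{DM}. Dilation arguments do not reach $p=1$, since
they end with a conditional expectation, which is unbounded on weak $L^1$ (see
\cite{Ba} for a recent account of this difficulty). On von Neumann algebras
there is a problem even for $p>1$. Junge, Le~Merdy and Xu \cite{JLMX} obtained
the $H^\infty$-calculus for semigroups with suitable dilations, and left open
whether every diffusion semigroup has one. The second family consists of the
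H\"ormander--Mikhlin Schur multipliers of Conde-Alonso, Gonz\'alez-P\'erez,
Parcet and Tablate \cite{CGPT}. Their boundedness on the Schatten classes $S^p$,
$1<p<\infty$, was derived from a $BMO$ estimate, which leaves the weak type
$(1,1)$ inequality open.

Our main result (Theorem~\ref{main} below) covers both families. It states that
an $L^2$-bounded operator $T$ is of weak type $(1,1)$ as soon as there is a
generator $A$ of an $L^1$- and $L^2$-contractive semigroup such that $A+TA$ and
$A-TA$ are generators of the same kind. A suitable combination of conditional
expectations serves as $A$ when $T$ is a martingale transform, so the theorem
contains the inequality of \cite{Ra} for transforms by signs. Resolvents of a
square root lead to the weak type $(1,1)$ inequality for the
$H^\infty$-calculus of an arbitrary generator, on every sector larger than a
half-plane (Theorem~\ref{calculus}). The half-angle $\pi/2$ cannot be lowered,
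and we are not aware of this statement even for commutative algebras.
Interpolation then settles the question of \cite{JLMX}, without any positivity
assumption. For Schur multipliers no generator is given in advance, and we build
one from the symbol. This yields the endpoint estimate for the multipliers of
\cite{CGPT}, under a weaker hypothesis: more than $n/2$ derivatives in one
variable and only H\"older continuity in the other (Theorem~\ref{schur}).

The proof replaces Cuculescu's projections by the solution of an obstacle
problem (Proposition~\ref{decomposition}). The idea of using an obstacle problem
in place of the Calder\'on--Zygmund decomposition is due to Ouyang, Spector and
Stockdale \cite{OSS}, who used the fractional Laplacian to bound the Riesz
transforms on $\R^n$ independently of the dimension. Decompositions of this kind
go back to the filling scheme of Chacon and Ornstein \cite{CO} and to the
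$L^1$-theory of Brezis and Strauss \cite{BS}. Our contribution is a version for
operators that uses no order structure, together with a form of Kato's
inequality \cite{Ka} that controls the bad part through $L^1$-contractivity
alone. The hypothesis on $T$ is suggested by the L\'evy multipliers of Ba\~nuelos
and Bogdan \cite{BB}, and the construction for Schur multipliers uses an
iteration in the manner of Rubio de Francia \cite{RdF}.

Sect.~2 fixes notation and establishes the decomposition. Sect.~3 contains the
main theorem and its consequences for martingales and for sums of generators.
Functional calculus is treated in Sect.~4 and Schur multipliers in Sect.~5. The
last section has a remark on the class $L\log L$ and two open questions.

We follow \cite{FK} for measurable operators and \cite{Ha} for sectorial
operators.

\section{Preliminaries}

Throughout, $\M$ is a von Neumann algebra with a normal faithful semi-finite
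trace $\tau$, and $L^p=L^p(\M,\tau)$. We write $\ip xy=\tau(y^*x)$ for the inner
product of $L^2$, and $\|T\|$ for the norm of an operator $T$ on $L^2$. If $x$
is $\tau$-measurable, we set
$$\lambda_s(x)=\tau\big(\chi_{(s,\infty)}(|x|)\big)\quad(s\ge0),\qquad
\|x\|_{1,\infty}=\sup_{s>0}s\lambda_s(x).$$
For $s,t\ge0$ and every projection $e\in\M$,
\begin{equation}\label{dist}
\lambda_{s+t}(x+y)\le\lambda_s(x)+\lambda_t(y),\qquad
\max\{\lambda_0(ex),\lambda_0(xe)\}\le\tau(e).
\end{equation}
In particular $\|x+y\|_{1,\infty}\le2\|x\|_{1,\infty}+2\|y\|_{1,\infty}$. The
quasi-norm $\|\cdot\|_{1,\infty}$ is lower semi-continuous for convergence in
measure \cite[Lemma~3.4]{FK}, hence for convergence in $L^2$. An operator $T$ on
$L^2$ is of \emph{weak type $(1,1)$ with constant $C$} if
$\|Tx\|_{1,\infty}\le C\|x\|_1$ for $x\in L^1\cap L^2$. It then extends by
continuity to $L^1$. We also use that, for $x\in L^2$,
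\begin{equation}\label{dual}
\|x\|_1=\sup\{\Re\ip xz:\ z\in L^2,\ \|z\|_\infty\le1\},
\end{equation}
and the same formula with $1$ and $\infty$ exchanged. Thus $\|\cdot\|_1$ and
$\|\cdot\|_\infty$ are weakly lower semi-continuous on $L^2$.

\begin{definition}
A linear map $R$ on $L^2$ is a \emph{bicontraction} if $\|R\|\le1$ and
$\|Rx\|_1\le\|x\|_1$ for all $x\in L^1\cap L^2$. An operator $A$ on $L^2$, with
domain $D(A)$, is a \emph{generator} if $-A$ generates a strongly continuous
semigroup $(e^{-tA})_{t\ge0}$ of bicontractions.
\end{definition}

By \eqref{dual}, averages and strong limits of bicontractions are
bicontractions. It follows that $c(1-R)$ is a generator whenever $c\ge0$ and $R$
is a bicontraction. It also follows that $(1+hA)^{-1}$ is a bicontraction
whenever $h>0$ and $A$ is a generator. Every generator satisfies
$\Re\ip{Ax}x\ge0$ on $D(A)$, so that $\|A(A+\eps)^{-1}\|\le1$ for $\eps>0$. By
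the mean ergodic theorem, $A(A+\eps)^{-1}$ converges strongly, as $\eps\to0$, to
the orthogonal projection onto $\overline{\operatorname{ran}A}=(\ker A)^\perp$.

For $a>0$ and $w\in L^2$ with polar decomposition $w=v|w|$, put
$$\mathsf S_a(w)=v(|w|-a)_+,\qquad
\mathsf R_a(w)=w-\mathsf S_a(w)=v\min(|w|,a).$$
The following facts about this truncation are standard.

\begin{lemma}\label{threshold}
Let $w,w'\in L^2$. Then:
\begin{itemize}
\item[(i)] $\mathsf S_a(w)\in L^1$, $\|\mathsf R_a(w)\|_\infty\le a$ and
$\ip{\mathsf R_a(w)}{\mathsf S_a(w)}=a\|\mathsf S_a(w)\|_1$;
\item[(ii)] $\|w\|_1=\|\mathsf S_a(w)\|_1+\|\mathsf R_a(w)\|_1$;
\item[(iii)] $\|\mathsf S_a(w)-\mathsf S_a(w')\|_2\le\|w-w'\|_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Functional calculus and the inequality $(t-a)_+\le t^2/a$ give (i) and (ii). By
(i), $\Re\ip{\mathsf R_a(w)-\mathsf R_a(w')}{\mathsf S_a(w)}\ge0$. Adding the
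same inequality with $w$ and $w'$ exchanged, we get
$$\Re\ip{\mathsf R_a(w)-\mathsf R_a(w')}{\mathsf S_a(w)-\mathsf S_a(w')}\ge0 .$$
Expanding $\|w-w'\|_2^2$ now gives (iii).
\end{proof}

We can now state our substitute for the Calder\'on--Zygmund decomposition. The
element $g$ below is the good part, and the supports of $u$ play the role of the
exceptional set.

\begin{proposition}\label{decomposition}
Let $A$ be a generator, $x\in L^1\cap L^2$ and $\alpha,\eps>0$. There are
$g\in L^1\cap L^\infty$ and $u\in D(A)$, with polar decomposition $u=v|u|$, such
that $x=g+(A+\eps)u$ and:
\begin{itemize}
\item[(i)] $\|g\|_\infty\le\alpha$ and $\|g\|_1\le\|x\|_1$;
\item[(ii)] $\tau(v^*v)\le\|x\|_1/\alpha$, so that $v\in L^2$;
\item[(iii)] $\Re\ip{Au}v\le\|x\|_1$.
\end{itemize}
\end{proposition}

\begin{proof}
For $h>0$ let $J_h=(1+hA)^{-1}$. By Lemma~\ref{threshold}(iii), the map
$$u\longmapsto(1+h\eps)^{-1}\mathsf S_{h\alpha}(hx+J_hu)$$
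is a strict contraction of $L^2$. Let $u_h$ be its fixed point. Then
$u_h\in L^1$ by Lemma~\ref{threshold}(i). Set
$$y_h=J_hu_h,\qquad w_h=hx+y_h,\qquad g_h=h^{-1}\mathsf R_{h\alpha}(w_h).$$
We have $w_h=(1+h\eps)u_h+hg_h$ and $u_h-y_h=hAy_h$. Together with
Lemma~\ref{threshold}(i), this gives
\begin{equation}\label{approx}
x=g_h+Ay_h+\eps u_h,\qquad \|g_h\|_\infty\le\alpha,\qquad
\ip{g_h}{u_h}=\alpha\|u_h\|_1 .
\end{equation}
Since $J_h$ is a bicontraction, Lemma~\ref{threshold} also gives
\begin{align*}
(1+h\eps)\|u_h\|_1+h\|g_h\|_1&=\|w_h\|_1\le h\|x\|_1+\|u_h\|_1,\\
(1+h\eps)\|u_h\|_2&\le\|w_h\|_2\le h\|x\|_2+\|u_h\|_2 .
\end{align*}
Therefore
$$\eps\|u_h\|_1+\|g_h\|_1\le\|x\|_1,\qquad \eps\|u_h\|_2\le\|x\|_2,\qquad
\|g_h\|_2^2\le\alpha\|x\|_1 .$$
By \eqref{approx}, the family $(y_h)$ is bounded in the Hilbert space $D(A)$
with its graph norm. In particular $\|u_h-y_h\|_2\to0$ as $h\to0$.

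Choose a sequence $h\to0$ along which $y_h\to u$ weakly in $D(A)$ and
$g_h\to g$ weakly in $L^2$. Then $x=g+(A+\eps)u$. By weak lower semi-continuity,
(i) holds and $u\in L^1$. The quadratic form $y\mapsto\Re\ip{(A+\eps)y}y$ is
non-negative and continuous on $D(A)$, so it is weakly lower semi-continuous
there. From \eqref{approx},
$$\alpha\|u_h\|_1=\Re\ip{x-(A+\eps)y_h}{y_h}+o(1).$$
Passing to the limit, we obtain
\begin{equation}\label{contact}
\alpha\|u\|_1\le\Re\ip{x-(A+\eps)u}u=\Re\ip gu .
\end{equation}

Let $r=v^*v$ and $b=\alpha\mathbf 1-\frac12(v^*g+g^*v)$. Then $b\ge0$ by (i),
while \eqref{contact} says that $\tau(|u|^{1/2}b|u|^{1/2})\le0$. Hence
$b^{1/2}|u|^{1/2}=0$, and so $rbr=0$. Since $g\in L^1$ and $rv^*=v^*$, we
conclude that
$$\alpha\tau(r)=\Re\tau(v^*g)\le\|g\|_1\le\|x\|_1 .$$
This is (ii). Finally,
$\Re\ip{Au}v=\Re\tau(v^*x)-\alpha\tau(r)-\eps\|u\|_1\le\|x\|_1$, which is (iii).
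\end{proof}

\section{Main Result}

In the following statement, the operators $(1\pm T)A$ are defined on $D(A)$.

\begin{theorem}\label{main}
Let $A$ be a generator and let $T$ be a bounded operator on $L^2$ such that:
\begin{itemize}
\item[(i)] $T$ vanishes on $\ker A$;
\item[(ii)] $(1+T)A$ and $(1-T)A$ are restrictions of generators.
\end{itemize}
Then for every $x\in L^1\cap L^2$,
\begin{equation}\label{weak}
\|Tx\|_{1,\infty}\le(6\|T\|+2)\|x\|_1 .
\end{equation}
\end{theorem}

\noindent{\bf Proof of Theorem~\ref{main}:} We may assume that $T\ne0$. Let
$A_+$ and $A_-$ be generators extending $(1+T)A$ and $(1-T)A$. We proceed in
four steps.

\medskip
\noindent Step~1. ({\it Regularization and decomposition}). Put
$T_\eps=TA(A+\eps)^{-1}$. Then $\|T_\eps\|\le\|T\|$, and (i) implies that
$T_\eps x\to Tx$ in $L^2$ as $\eps\to0$. It is therefore enough to prove
\eqref{weak} with $T_\eps x$ on the left-hand side. Fix $\eps>0$ and $s>0$, and
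apply Proposition~\ref{decomposition} with $\alpha=s/(\sqrt2\|T\|)$. We get
\begin{equation}\label{split}
T_\eps x=T_\eps g+TAu .
\end{equation}
Let $l=vv^*$ and $r=v^*v$ be the left and right supports of $u$. They have the
same trace, which is at most $\|x\|_1/\alpha$. We write $l^\perp=\mathbf 1-l$
and $r^\perp=\mathbf 1-r$.

\medskip
\noindent Step~2. ({\it An inequality of Kato type}).

\begin{lemma}\label{kato}
If $B$ is a generator and $u\in D(B)$, then
$\|l^\perp(Bu)r^\perp\|_1\le\Re\ip{Bu}v$.
\end{lemma}

\begin{proof}
Note that $u\in L^1$, since $\tau(r)<\infty$. Let $z\in L^2$ satisfy
$\|z\|_\infty\le1$ and $z=l^\perp zr^\perp$. Then $v-z\in L^2$, and
$(v-z)^*(v-z)=r+z^*z\le\mathbf 1$. Moreover $\ip u{v-z}=\|u\|_1$. Hence, for
$t\ge0$,
$$\Re\ip{e^{-tB}u}{v-z}\le\|e^{-tB}u\|_1\le\|u\|_1=\ip u{v-z}.$$
Differentiating at $t=0$ gives $\Re\ip{Bu}z\le\Re\ip{Bu}v$. We take the supremum
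over $z$ and use \eqref{dual}.
\end{proof}

\noindent Step~3. ({\it The bad part away from the supports}).

\begin{lemma}\label{bad}
$\|l^\perp(TAu)r^\perp\|_1\le\|x\|_1$.
\end{lemma}

\begin{proof}
We have $2TAu=A_+u-A_-u$ and $2Au=A_+u+A_-u$. Applying Lemma~\ref{kato} to $A_+$
and to $A_-$, we get
$$2\|l^\perp(TAu)r^\perp\|_1\le\Re\ip{A_+u}v+\Re\ip{A_-u}v=2\Re\ip{Au}v .$$
The lemma follows from Proposition~\ref{decomposition}(iii).
\end{proof}

\noindent Step~4. ({\it Estimate of the distribution function}). Let
$y=T_\eps x$. By \eqref{split},
$$y=ly+l^\perp yr+l^\perp(T_\eps g)r^\perp+l^\perp(TAu)r^\perp .$$
We apply \eqref{dist}, then Chebyshev's inequality in $L^2$ for the third term
and in $L^1$ for the fourth. Since $\|g\|_2^2\le\alpha\|x\|_1$, this gives
\begin{align*}
\lambda_s(y)&\le\tau(l)+\tau(r)+\frac4{s^2}\|T_\eps g\|_2^2
+\frac2s\|l^\perp(TAu)r^\perp\|_1\\
&\le\Big(\frac2\alpha+\frac{4\alpha\|T\|^2}{s^2}+\frac2s\Big)\|x\|_1
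=\frac{4\sqrt2\,\|T\|+2}{s}\,\|x\|_1 .
\end{align*}
As $4\sqrt2<6$, the theorem is proved. \qed

\medskip
We record the usual consequence for $p>1$.

\begin{corollary}\label{Lp}
Suppose that $\|T\|\le K$ and that $T$ is of weak type $(1,1)$ with constant
$K$. Then $T$ has norm at most $CK/(p-1)$ on $L^p$ for $1<p\le2$, where $C$ is
an absolute constant. In Theorem~\ref{main}, one may take $K=6\|T\|+2$.
\end{corollary}

\begin{proof}
We may take $K=1$. Splitting $x$ at height $s$ gives
\begin{equation}\label{marc}
\lambda_{2s}(Tx)\le s^{-1}\tau\big(|x|\chi_{(s,\infty)}(|x|)\big)
+s^{-2}\tau\big(|x|^2\chi_{[0,s]}(|x|)\big).
\end{equation}
Integration against $s^{p-1}\,ds$ settles the range $1<p\le3/2$. The remaining
range follows from the Riesz--Thorin theorem.
\end{proof}

Let us check that Theorem~\ref{main} contains the inequality for martingale
transforms.

\begin{corollary}[Randrianantoanina \cite{Ra}]
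If $(x_k)_{k=1}^N$ is a martingale in $L^1$ with differences $dx_k$, and
$-1\le\epsilon_k\le1$, then
$\|\sum_k\epsilon_k\,dx_k\|_{1,\infty}\le8\|x_N\|_1$.
\end{corollary}

\begin{proof}
Let $\E_1,\dots,\E_N$ be the conditional expectations of the filtration. We may
assume that $\E_N$ is the identity. Put $\E_0=0$ and $\Delta_k=\E_k-\E_{k-1}$.
If $0\le a_1\le\dots\le a_N$, then
$$\sum_{k=1}^Na_k\Delta_k=a_N-\sum_{k=1}^{N-1}(a_{k+1}-a_k)\E_k$$
is a generator. Take $\rho>1$ and $\gamma=(\rho-1)/(\rho+1)$, and set
$A=\sum\rho^k\Delta_k$ and $T=\gamma\sum\epsilon_k\Delta_k$. The sequences
$((1\pm\gamma\epsilon_k)\rho^k)_k$ are non-negative and non-decreasing, so
Theorem~\ref{main} applies. It gives the constant $6+2/\gamma$, and we let
$\rho\to\infty$.
\end{proof}

\begin{remark}
We do not claim that the constants above are sharp. In particular, the problem
of the best constant for martingale transforms, raised in \cite{Ra}, is not
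addressed here.
\end{remark}

The next corollary says that an $L^2$-estimate for a sum of two generators
always extends to the endpoint. The two generators need not commute.

\begin{corollary}\label{sums}
Let $A_1$ and $A_2$ be generators and let $D=D(A_1)\cap D(A_2)$. Assume that
$1+A_1+A_2$ maps $D$ onto $L^2$, and that $\|A_1x\|_2\le c\|(A_1+A_2)x\|_2$ for
$x\in D$. Then
$$\|A_1x\|_{1,\infty}\le(12c+9)\|(A_1+A_2)x\|_1,\qquad x\in D .$$
\end{corollary}

\begin{proof}
By the Lumer--Phillips theorem and Trotter's product formula,
$A=\frac12(A_1+A_2)$, with domain $D$, is a generator. Define $T$ on
$\operatorname{ran}A$ by $TAx=\frac12(A_1-A_2)x$. Extend it by continuity to the
closure, and by $0$ on $\ker A$. Then $\|T\|\le2c+1$, and $(1+T)A$ and $(1-T)A$
are restrictions of $A_1$ and $A_2$. With $f=(A_1+A_2)x$ we have
$A_1x=\frac12(f+Tf)$. Hence $\|A_1x\|_{1,\infty}\le\|f\|_1+\|Tf\|_{1,\infty}$,
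and Theorem~\ref{main} concludes the proof.
\end{proof}

One special case is the endpoint form of Lamberton's theorem \cite{La}.

\begin{corollary}
Let $A$ be a generator whose semigroup is bounded analytic on $L^2$. There is a
constant $C$ such that
$$\|f'\|_{1,\infty}+\|Af\|_{1,\infty}\le C\|f'+Af\|_1$$
for all $f\in H^1(\R_+;L^2)\cap L^2(\R_+;D(A))$ with $f(0)=0$. Here the norms
are those associated with $L^\infty(\R_+)\overline\otimes\M$.
\end{corollary}

\begin{proof}
Let $A_1=d/dt$ correspond to the right translations, and let $A_2=1\otimes A$.
Both are generators. The hypotheses of Corollary~\ref{sums}, in either order,
express the maximal $L^2$-regularity of bounded analytic semigroups on Hilbert
space, which is de~Simon's theorem \cite{dS}.
\end{proof}

\section{Functional calculus of contraction semigroups}

Let $\Sigma_\omega=\{z\ne0:|\arg z|<\omega\}$ with $\pi/2<\omega<\pi$, and let
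$A$ be a generator. For $m\in H^\infty(\Sigma_\omega)$, the operator $m(A)$ is
defined on $\overline{\operatorname{ran}A}$ by the sectorial calculus, and we
set it equal to $0$ on $\ker A$. The map $m\mapsto m(A)$ is multiplicative, and
$\|m(A)\|\le\|m\|_\infty$ by von Neumann's inequality
\cite[Theorem~7.1.7]{Ha}. If $F\in H^\infty(\Sigma_\omega)$ decays like a power
at $0$ and at $\infty$, then
\begin{equation}\label{cauchy}
F(A)=\frac1{2\pi\ii}\int_{\partial\Sigma_\vartheta}F(\zeta)(\zeta-A)^{-1}\,d\zeta,
\qquad \pi/2<\vartheta<\omega .
\end{equation}

\begin{theorem}\label{calculus}
Let $A$ be a generator, $\pi/2<\omega<\pi$ and $m\in H^\infty(\Sigma_\omega)$.
Then
$$\|m(A)x\|_{1,\infty}\le32\,|\cos\omega|^{-3/2}\,\|m\|_\infty\|x\|_1,
\qquad x\in L^1\cap L^2 .$$
\end{theorem}

\begin{proof}
Suppose first that $\|m\|_\infty\le1$ and that $m$ is real on $(0,\infty)$. Fix
$\vartheta\in(\pi/2,\omega)$ and put $c=|\cos\vartheta|$. Define
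$$\nu(t)=\frac1\pi\int_0^\infty e^{-ts}\frac{\sqrt s}{1+s}\,ds,\qquad t>0 .$$
This is a probability density on $(0,\infty)$, and a change of variable shows
that $\nu(ct)\le c^{-3/2}\nu(t)$. The standard formula for the resolvent of the
square root reads
$$P:=(1+A^{1/2})^{-1}=\frac1\pi\int_0^\infty\frac{\sqrt s}{1+s}(s+A)^{-1}\,ds
=\int_0^\infty\nu(t)e^{-tA}\,dt .$$
Thus $G=1-P$ is a generator, and $\ker G=\ker A^{1/2}=\ker A$.

Let $F(z)=m(z)\sqrt z\,(1+\sqrt z)^{-2}$, so that $F(A)=m(A)PG$. For
$\Re\zeta<0$ we have $(\zeta-A)^{-1}=-\int_0^\infty e^{t\zeta}e^{-tA}\,dt$.
Inserting this in \eqref{cauchy}, we get
$$F(A)=\int_0^\infty k(t)e^{-tA}\,dt,\qquad
k(t)=-\frac1{2\pi\ii}\int_{\partial\Sigma_\vartheta}e^{t\zeta}F(\zeta)\,d\zeta .$$
The function $k$ is real because $F(\bar z)=\overline{F(z)}$. Cauchy's theorem,
applied to $F(\zeta)/\zeta$, shows that $\int_0^\infty k(t)\,dt=0$. On
$\partial\Sigma_\vartheta$ we have $|1+\sqrt\zeta|^2\ge1+|\zeta|$, and therefore
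$$|k(t)|\le\frac1\pi\int_0^\infty e^{-cts}\frac{\sqrt s}{1+s}\,ds
=\nu(ct)\le c^{-3/2}\nu(t).$$
Consequently both functions $\nu\mp c^{3/2}k$ are probability densities. With
$T=c^{3/2}m(A)P$, the operators
$$(1\pm T)G=1-\int_0^\infty\big(\nu(t)\mp c^{3/2}k(t)\big)e^{-tA}\,dt$$
are then generators. Since $\|T\|\le c^{3/2}$ and $T$ vanishes on $\ker G$,
Theorem~\ref{main} shows that $m(A)P$ is of weak type $(1,1)$ with constant
$6+2c^{-3/2}\le8c^{-3/2}$.

Now apply this to the generator $\delta A$ and the function $m(\cdot/\delta)$,
where $\delta>0$. We obtain the same bound for
$m(A)(1+\delta^{1/2}A^{1/2})^{-1}$. These operators converge strongly to $m(A)$
as $\delta\to0$. Letting also $\vartheta\to\omega$, we get the constant
$8|\cos\omega|^{-3/2}$.

A general $m$ can be written as $m_1+\ii m_2$, where each $m_j$ is real on
$(0,\infty)$ and $\|m_j\|_\infty\le\|m\|_\infty$. The quasi-triangle inequality
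finishes the proof.
\end{proof}

A \emph{diffusion semigroup} in the sense of \cite[Chapter~5]{JLMX} is a
weak$^*$-continuous semigroup of normal contractions of $\M$ that are
self-adjoint with respect to $\tau$. It acts contractively on every $L^p$, and
so corresponds to a self-adjoint generator. The following corollary therefore
answers the question of \cite{JLMX}.

\begin{corollary}\label{JLMX}
Let $1<p<\infty$. If $A$ and $A^*$ are generators and $\pi/2<\omega<\pi$, then
$$\|m(A)x\|_p\le C_\omega\,\frac{p^2}{p-1}\,\|m\|_\infty\|x\|_p,
\qquad m\in H^\infty(\Sigma_\omega).$$
If $A$ is a self-adjoint generator, then it has a bounded
$H^\infty(\Sigma_\omega)$-calculus on $L^p$ for every
$\omega>\pi|\frac1p-\frac12|$.
\end{corollary}

\begin{proof}
For $p\le2$, the inequality follows from Theorem~\ref{calculus} and
Corollary~\ref{Lp}. For $p>2$, apply this case to $A^*$ and use duality.

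The second assertion follows from the first by the argument of
\cite[Chapter~5]{JLMX}, which we recall. The imaginary powers $A^{\ii s}$ are
contractions on $L^2$. By the first part, they have norm
$O(e^{\omega|s|})$ on $L^q$ for all $1<q<\infty$ and $\omega>\pi/2$. By
interpolation, their norm on $L^p$ is $O(e^{\vartheta|s|})$ for every
$\vartheta>\pi|\frac1p-\frac12|$. By \cite[Theorem~5.4]{CDMY}, an operator with
a bounded $H^\infty$-calculus on some sector, whose imaginary powers grow at
most like $e^{\vartheta|s|}$, has such a calculus on $\Sigma_\omega$ for all
$\omega>\vartheta$.
\end{proof}

For Poisson semigroups, Theorem~\ref{calculus} gives exact counterparts of the
weak type inequalities for martingale transforms and square functions.

\begin{corollary}\label{poisson}
Let $A$ be a generator, $P_t=e^{-tA^{1/2}}$ and $0<t_0<\dots<t_N$. For
$x\in L^1\cap L^2$ put $x_k=P_{t_k}x-P_{t_{k-1}}x$. There is an absolute
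constant $C$ such that $\|\sum_k\epsilon_kx_k\|_{1,\infty}\le C\|x\|_1$ for all
signs $\epsilon_k$, and
$$\inf_{x_k=y_k+z_k}\Big\{\Big\|\Big(\sum_k|y_k|^2\Big)^{1/2}\Big\|_{1,\infty}
+\Big\|\Big(\sum_k|z_k^*|^2\Big)^{1/2}\Big\|_{1,\infty}\Big\}\le C\|x\|_1 .$$
\end{corollary}

\begin{proof}
On $\Sigma_{3\pi/4}$, the function
$\sum_k\epsilon_k(e^{-t_k\sqrt z}-e^{-t_{k-1}\sqrt z})$ is bounded by
$\int_0^\infty|\sqrt z|e^{-t\Re\sqrt z}\,dt\le1/\cos(3\pi/8)$. This gives the
first inequality. Let $(r_k)$ be the Rademacher functions. Averaging the
distribution functions over the signs bounds the weak $L^1$-norm of
$\sum r_k\otimes x_k$. By Cadilhac's Khintchine inequality in weak $L^1$
\cite{Ca}, that norm dominates the infimum above, up to an absolute constant.
\end{proof}

\begin{remarks}
(1) Theorem~\ref{calculus} fails for every $\omega<\pi/2$, even for commutative
self-adjoint Markov semigroups. Otherwise Corollary~\ref{Lp} would give a
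bounded $H^\infty(\Sigma_\omega)$-calculus on all $L^p$ with $1<p<2$. For the
Ornstein--Uhlenbeck operator this requires $\omega\ge\arcsin(2/p-1)$
\cite{GMMST}, which is false when $p$ is close to $1$.

(2) Let $\psi$ be a conditionally negative definite length on a discrete group,
amenable or not. Multiplication of Fourier coefficients by $\psi$ is a generator
on the group von Neumann algebra. Hence the Fourier multipliers $m(\psi(g))$,
with $m$ as in Theorem~\ref{calculus}, are of weak type $(1,1)$. An example is
$|g|^{\ii s}$ on a free group.
\end{remarks}

\section{H\"ormander--Mikhlin Schur multipliers revisited}

Let $\N=\M\overline\otimes B(L^2(\R^n))$, and identify $L^2(\N)$ with the space
of kernels $L^2(\R^n\times\R^n;L^2(\M))$. The Schur multiplier $S_M$ multiplies
a kernel by the bounded function $M(x,y)$. When $\M=\mathbb C$, the spaces
$L^p(\N)$ are the Schatten classes.

Fix a real function $\varphi\in C^\infty(\R^n)$, supported in
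$\{1/2\le|\xi|\le2\}$, such that $\sum_{j\in\Z}\varphi(2^{-j}\xi)=1$ for
$\xi\ne0$. We denote by $H^\sigma$ the $L^2$-Sobolev space on $\R^n$.

\begin{theorem}\label{schur}
Let $\sigma>n/2$ and $0<\delta\le1$. Let $M$ be continuous on $\{x\ne y\}$, and
assume that:
\begin{itemize}
\item[(a)] $\|\xi\mapsto\varphi(\xi)M(x,x+2^j\xi)\|_{H^\sigma}\le1$ for all
$x\in\R^n$ and $j\in\Z$;
\item[(b)] $|M(x,y)-M(x',y)|\le(|x-x'|/|x-y|)^\delta$ whenever
$|x-x'|\le|x-y|/2$.
\end{itemize}
Then $S_M$ is of weak type $(1,1)$ on $\N$, with a constant that depends only on
$n$, $\sigma$, $\delta$ and $\varphi$.
\end{theorem}

Up to a constant factor, (a) and (b) follow from the condition
$$|\partial_x^\gamma M(x,y)|+|\partial_y^\gamma M(x,y)|\le|x-y|^{-|\gamma|},
\qquad|\gamma|\le[n/2]+1,$$
of \cite{CGPT}. The adjoint of $S_M$ is $S_{\overline M}$, so
Corollary~\ref{Lp} and duality recover the bound $Cp^2/(p-1)$ on $L^p(\N)$
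proved there.

In the rest of this section, constants depend only on $n$, $\sigma$, $\delta$
and $\varphi$. By (a) and the Sobolev embedding, $|M|\le C$. Taking real and
imaginary parts, we may assume that $M$ is real. We set $M(x,x)=0$ and
$$M_l(x,y)=\varphi(2^{-l}(y-x))M(x,y),\qquad l\in\Z .$$
Choose $s$ with $n/2<s<\min(\sigma,n/2+1)$, and put
$$\beta=\min\{s-n/2,\ \delta(1-s/\sigma)\}\in(0,1).$$
For a map $a$ from $\R^n$ into a real Hilbert space, let $[a]_j$ be the least
constant such that
$$\|a(x)-a(x')\|\le[a]_j\,(2^{-j}|x-x'|)^\beta\qquad(x,x'\in\R^n).$$
Fix a smooth even function $h\ge0$ with $\|h\|_2=1$ and $\{h>0\}=\{|z|<2\}$. Set
$$a^0(x)=h(x-\cdot)\in L^2(\R^n),\qquad \theta(x-y)=\ip{a^0(x)}{a^0(y)} .$$
Then $\theta$ is smooth, positive for $|\xi|<4$ and zero elsewhere. Let
$L=[a^0]_0+1$. We denote by $\K_j$ the set of kernels
$\kappa(x,y)=\ip{a(x)}{a(y)}$ such that
$$\|a(x)\|=1\ \text{ for all }x,\qquad [a]_j\le L,\qquad
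\kappa(x,y)=0\ \text{ for }|x-y|\ge2^{j+2}.$$
For instance, $\theta(2^{-j}(x-y))$ belongs to $\K_j$. Given $J\in\Z$, let
$\Psi_J$ be the set of kernels
\begin{equation}\label{psi}
\psi=\sum_{j\le J}2^{j\beta}(1-\kappa_j),\qquad\kappa_j\in\K_j .
\end{equation}
Our generator will be the Schur multiplier given by a sum of such kernels. The
first lemma factorizes $M\psi$ one scale at a time.

\begin{lemma}\label{factor}
There is a constant $C_0$ with the following property. For every
$\psi\in\Psi_J$ and $l\le J$, there are maps $c$ and $d$ into a real Hilbert
space such that:
\begin{itemize}
\item[(i)] $M_l(x,y)\psi(x,y)=2^{l\beta}\ip{c(x)}{d(y)}$;
\item[(ii)] $\sup\|c\|$, $\sup\|d\|$, $[c]_l$ and $[d]_l$ are at most $C_0$;
\item[(iii)] $\ip{c(x)}{c(y)}=\ip{d(x)}{d(y)}=0$ for $|x-y|\ge2^{l+2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Conditions (a) and (b) are invariant under dyadic dilations, so we may assume
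that $l=0$ and $J\ge0$. Let $k(x,y)=M_0(x,y)/\theta(x-y)$, with the value $0$
where $M_0$ vanishes. We factorize $k$ and $\theta\psi$ separately.

Since $1/\theta$ is smooth near the support of $\varphi$, condition (a) gives
$\|k(x,\cdot)\|_{H^\sigma}\le C$. Next,
$$|k(x,y)-k(x',y)|\le C|x-x'|^\delta .$$
For $|x-x'|\le1/8$ this follows from (b), the boundedness of $M$ and the
smoothness of $\varphi/\theta$. For $|x-x'|>1/8$ it follows from the boundedness
of $k$. As $k(x,\cdot)$ is supported in a ball of radius $2$, we get
$\|k(x,\cdot)-k(x',\cdot)\|_2\le C|x-x'|^\delta$. Now use the inequality
$$\|f\|_{H^s}\le\|f\|_2^{1-s/\sigma}\|f\|_{H^\sigma}^{s/\sigma}.$$
It shows that $c_1(x)=k(x,\cdot)$ is a bounded $\beta$-H\"older map into $H^s$.
Let $d_1(y)\in H^s$ represent evaluation at $y$. The embedding of $H^s$ in
$C^{s-n/2}$ shows that $d_1$ is also bounded and $\beta$-H\"older. By
construction, $k(x,y)=\ip{c_1(x)}{d_1(y)}$.

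Write $\kappa_j(x,y)=\ip{a_j(x)}{a_j(y)}$ in \eqref{psi}, so that
$1-\kappa_j(x,y)=\frac12\|a_j(x)-a_j(y)\|^2$. Where $M_0\ne0$ we have
$|x-y|\ge1/2$, hence $\kappa_j(x,y)=0$ for $j\le-3$. On that set,
$$\psi(x,y)=w+\tfrac12\|b(x)-b(y)\|^2,$$
where $w=\sum_{j\le-3}2^{j\beta}$ and $b=(2^{j\beta/2}a_j)_{-2\le j\le J}$. The
map $b$ takes values in the Hilbertian direct sum $H$ of the target spaces, and
$$[b]_0^2\le L^2\sum_{j\ge-2}2^{-j\beta}\le C .$$
Put $b_z(x)=b(x)-b(z)$, and define maps into $L^2(\R^n,dz;\R^2\oplus H)$ by
\begin{align*}
c_2(x)(z)&=h(x-z)\,\big(w+\tfrac12\|b_z(x)\|^2,\ 1,\ b_z(x)\big),\\
d_2(y)(z)&=h(y-z)\,\big(1,\ \tfrac12\|b_z(y)\|^2,\ -b_z(y)\big).
\end{align*}
Since $b_z(x)-b_z(y)=b(x)-b(y)$, we have
$$\ip{c_2(x)}{d_2(y)}=\theta(x-y)\big(w+\tfrac12\|b(x)-b(y)\|^2\big).$$
Only the points $z$ with $|x-z|<2$ contribute to $c_2(x)$ and $d_2(x)$, and
$\|b_z(x)\|\le C$ whenever $|x-z|\le3$. Hence $c_2$ and $d_2$ are bounded and
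$\beta$-H\"older, with controlled constants, and they satisfy (iii). The maps
$c=c_1\otimes c_2$ and $d=d_1\otimes d_2$ have all the required properties.
\end{proof}

Let $X\subset\R^n$ be finite, and choose $J$ with
$2^J\ge\operatorname{diam}X$. Then $M=\sum_{l\le J}M_l$ on $X\times X$. Say that
a kernel on $X\times X$ is \emph{admissible with weight $w\ge0$} if it has the
form $w-\kappa$, where $\kappa$ is positive definite and $\kappa(x,x)=w$ for all
$x$. A positive definite kernel with unit diagonal defines a unital, completely
positive, trace preserving Schur multiplier. So an admissible kernel defines a
generator for the algebra $\M\overline\otimes B(\ell^2(X))$. Sums of admissible
kernels with summable weights are admissible. Every element of $\Psi_J$ is
admissible with weight $W=\sum_{j\le J}2^{j\beta}$.

Write $M^t(x,y)=M(y,x)$, and let $N$ denote either of the two kernels $M+M^t$
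and $\ii(M-M^t)$. Set $\eta=1/(4C_0)$.

\begin{lemma}\label{improve}
For every $\psi\in\Psi_J$ there is $\psi'\in\Psi_J$ such that both kernels
$\psi'\pm\eta^2N\psi$ are admissible on $X\times X$ with weight $W$.
\end{lemma}

\begin{proof}
Fix $l\le J$ and take $c$ and $d$ from Lemma~\ref{factor}. Define
$$\rho=\big(1-\eta^2\|c\|^2-\eta^2\|d\|^2\big)^{1/2},\qquad
a(x)=\big(\eta c(x),\ \eta d(x),\ \rho(x)a^0(2^{-l}x)\big).$$
Then $\|a(x)\|=1$ and $1/2\le\rho\le1$. Hence
$[\rho]_l\le[\rho^2]_l\le4\eta^2C_0^2=1/4$, and
$$[a]_l\le2\eta C_0+[\rho]_l+[a^0]_0\le L .$$
By Lemma~\ref{factor}(iii), the kernel $\kappa_l'(x,y)=\ip{a(x)}{a(y)}$ belongs
to $\K_l$.

Let $k_l(x,y)=\ip{c(x)}{d(y)}$. This kernel vanishes on the diagonal, because
$M_l$ does. The four kernels
$$\kappa_l'\pm\eta^2(k_l+k_l^t),\qquad\kappa_l'\pm\ii\eta^2(k_l-k_l^t)$$
thus have unit diagonal. They are also positive definite. Indeed, each one is the
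sum of $\rho(x)\rho(y)\theta(2^{-l}(x-y))$ and the Gram kernel of one of the
maps $\eta(c\pm d)$, $\eta(c\pm\ii d)$.

Set $\psi'=\sum_{l\le J}2^{l\beta}(1-\kappa_l')$. On $X\times X$ we have
$M\psi=\sum_{l\le J}2^{l\beta}k_l$. Since $\psi$ is symmetric, we also have
$M^t\psi=\sum_{l\le J}2^{l\beta}k_l^t$. The lemma follows by summing over $l$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{schur}:} We first work on the finite set
$X$. Start from any $\psi_0\in\Psi_J$, and define $\psi_{m+1}=\psi_m'$ by
Lemma~\ref{improve}. The kernel $\psi=\sum_{m\ge0}2^{-m}\psi_m$ is admissible.
So are the two kernels
$$\Big(1\pm\frac{\eta^2}2N\Big)\psi
=\psi_0+\sum_{m\ge0}2^{-m-1}\big(\psi_{m+1}\pm\eta^2N\psi_m\big).$$
If $x\ne y$ then $\psi(x,y)>0$, since the kernels in $\K_j$ vanish at $(x,y)$
for all sufficiently negative $j$. Hence $\ker S_\psi$ consists of the diagonal
matrices, and $S_N$ vanishes on them. Theorem~\ref{main} applies with
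$A=S_\psi$ and $T=\frac{\eta^2}2S_N$. Since
$$M=\tfrac12(M+M^t)-\tfrac\ii2\cdot\ii(M-M^t),$$
we conclude that $S_M$ is of weak type $(1,1)$ on
$\M\overline\otimes B(\ell^2(X))$. The constant is independent of $X$ and $\M$.

To pass to $\R^n$, divide $[-m,m)^n$ into dyadic cubes of side $2^{-m}$, and let
$X_m$ be the set of their centers. On a product $Q\times Q'$ of two such cubes,
let $M^{(m)}$ be the value of $M$ at the pair of centers. Put $M^{(m)}=0$
elsewhere. Then $S_{M^{(m)}}$ is the compression to $[-m,m)^n$, followed by the
multiplier just studied on $X_m$, with $\M$ replaced by
$\M\overline\otimes B(L^2(Q))$. These operators are therefore of weak type
$(1,1)$, uniformly in $m$. Finally, $M^{(m)}\to M$ boundedly and almost
everywhere. Hence $S_{M^{(m)}}f\to S_Mf$ in $L^2(\N)$ for every $f\in L^2(\N)$,
and the inequality passes to the limit. \qed

\begin{remark}
For divided differences no iteration is needed. Let $\phi$ be a real
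$1$-Lipschitz function, let $X\subset\R$ be finite, and put
$M(x,y)=(\phi(x)-\phi(y))/(x-y)$, with the value $0$ on the diagonal. Then
$$(1\pm M(x,y))\,|x-y|=\big|(x\pm\phi(x))-(y\pm\phi(y))\big| .$$
These two kernels and the kernel $|x-y|$ define generators, because
$e^{-t|\cdot|}$ is positive definite. So Theorem~\ref{main} gives the weak type
$(1,1)$ inequality of \cite{CPSZ} for $S_M$, with constant $8$.
\end{remark}

\section{Remarks on the class $L\log L$}

As with martingale transforms, the weak type inequality provides a substitute
for boundedness on $L^1$ when the trace is finite.

\begin{corollary}
Assume that $\tau(\mathbf 1)=1$, and let $T$ be as in Theorem~\ref{main}, or let
$T=m(A)$ be as in Theorem~\ref{calculus}. Then
$$\|Tx\|_1\le K+K\tau(|x|\log^+|x|),\qquad x\in L^2,$$
where $K$ depends only on $\|T\|$ in the first case, and only on $\omega$ and
$\|m\|_\infty$ in the second.
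\end{corollary}

\begin{proof}
Normalize $T$ as in the proof of Corollary~\ref{Lp}. Integrate \eqref{marc} over
$s\ge1$, and use $\lambda_{2s}(Tx)\le1$ for $s\le1$. This gives
$$\tfrac12\|Tx\|_1\le1+\tau(|x|\log^+|x|)+\|x\|_1 .$$
It remains to note that $\|x\|_1\le e+\tau(|x|\log^+|x|)$.
\end{proof}

Two natural questions are not covered by our results. The first concerns Stein's
multipliers of Laplace transform type \cite{St}. Theorem~\ref{calculus} handles
such functions of $A^{1/2}$, but in general not such functions of $A$ itself.

\begin{problem}
If $A$ is a self-adjoint generator, does Corollary~\ref{poisson} remain true
with $e^{-tA}$ in place of $P_t$?
\end{problem}

The second concerns the free Hilbert transforms of Mei and Ricard \cite{MR}.
They are bounded on $L^p$ for $1<p<\infty$, but we know of no generator for
which they satisfy the hypotheses of Theorem~\ref{main}.

\begin{problem}
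Are the free Hilbert transforms of weak type $(1,1)$?
\end{problem}

\end{document}
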